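\documentclass[12pt]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Sph}{\widehat{\mathbb C}}
\newcommand{\Cir}{{\mathbb S}^{1}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{pro}{Proposition}[section]
\newtheorem{teo}{Theorem}[section]
\newtheorem*{main}{Main Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{que}{Question}

\begin{document}

\title[Materialization of resonances]
{Materialization of resonances for circle diffeomorphisms of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{MSC-class. Primary: 37E10; Secondary: 37F50, 37F25, 30C62}
\maketitle

\section*{Abstract}
Arnold conjectured that an analytic circle diffeomorphism with irrational
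rotation number is analytically linearizable unless it has periodic orbits in
every complex neighborhood of the circle. P\'{e}rez-Marco showed that this is
false in general. We prove the conjecture, for all irrational rotation numbers,
when the diffeomorphism has a holomorphic extension with finitely many singular
values. This covers Arnold's family $x + a + b \sin 2 \pi x$ and all the
diffeomorphisms given by trigonometric polynomials or rational maps.

The main step holds for arbitrary analytic diffeomorphisms: the absence of such
orbits implies linearizability if the denominators of the convergents of the
rotation number eventually satisfy $\log \log q_{n+1} \leq q_{n}^{\gamma}$ for
some $\gamma <1$. In particular the conjecture is true for every Brjuno rotation
number.

Keywords: circle diffeomorphism, small divisors, periodic orbits,
renormalization, potential theory.

\section{Introduction}
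The conjugacy of a circle diffeomorphism to a rotation is one of the basic
problems with small divisors. In this paper a {\it circle diffeomorphism} is an
increasing real analytic diffeomorphism $f$ of $\R$ such that $f(x+1)=f(x)+1$.
Suppose that its rotation number $\theta$ is irrational and let $p_{n}/q_{n}$ be
the convergents of $\theta$. We say that $f$ is {\it linearizable} if it is
conjugated to $x \mapsto x+\theta$ by a circle diffeomorphism.

The arithmetic side of the problem is well understood. Arnold \cite{Arn61} proved
that $f$ is linearizable if $\theta$ is Diophantine and $f$ is close to a
rotation. Herman \cite{Her} and Yoccoz \cite{Yoc84} removed the closeness
assumption. Later Yoccoz \cite{Yoc02} found the optimal conditions. Near the
rotations it is the Brjuno condition $\sum q_{n}^{-1} \log q_{n+1} < \infty$.
For arbitrary diffeomorphisms it is a strictly stronger condition, called
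${\mathcal H}$.

Arnold also proposed a geometrical explanation of the divergence. The map $f$
extends holomorphically to an annulus around $\R/\Z$ in $\C/\Z$. If $f$ is
linearizable then a thin enough annulus contains no periodic orbit. He conjectured
that the converse is true (see \cite{Arn83} and the introduction of \cite{PM93}).
According to this conjecture the good rational approximations of $\theta$ can
only prevent linearization by {\it materializing} as complex periodic orbits that
accumulate on the circle.

P\'{e}rez-Marco \cite{PM93} disproved the conjecture. He constructed
non-linearizable diffeomorphisms with no periodic orbits near the circle for the
rotation numbers such that
\begin{equation}
\label{equ:pm}
\sum_{n} \frac{\log \log q_{n+1}}{q_{n}} = \infty .
\end{equation}
These examples are limits of an infinite construction. They give no information
on explicit maps such as those of the family
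\begin{equation}
\label{equ:arnold}
f(x) = x + a + b \sin 2 \pi x, \qquad |2 \pi b| < 1,
\end{equation}
of \cite{Arn61}. We show that for these maps the conjecture is true.

\subsection{Cycles near the circle}
Denote $S_{h} = \{ z \in \C : |\im z| < h \}$. Suppose that $f$ is holomorphic in
$S_{h}$. A {\it $p/q$-cycle} of $f$ in $S_{h}$ is an orbit
$z, f(z), \hdots, f^{q}(z)$ contained in $S_{h}$ and such that $f^{q}(z)=z+p$.
\begin{defi}
We say that the resonances of $f$ materialize if for every small $h>0$ there are
infinitely many $n$ such that $f$ has a $p_{n}/q_{n}$-cycle in $S_{h}$.
\end{defi}
Let $\hat{f}$ be the map of the unit circle $\Cir$ given by
$\hat{f}(e^{2 \pi i x}) = e^{2 \pi i f(x)}$. The next notion is due to
Epstein \cite{Eps}.
\begin{defi}
We say that $f$ is of finite type if $\hat{f}$ extends to a holomorphic map
$\hat{f}: \Omega \to \Sph$, defined in a connected open set
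$\Cir \subset \Omega \subset \Sph$, that is a covering over the complement of a
finite set $\Sigma \subset \Sph$.
\end{defi}
Rational maps $\hat{f}$ provide examples. So does every diffeomorphism such that
$f(x)-x$ is a trigonometric polynomial or a quotient of two of them
(remark \ref{rem:examples}). We prove:
\begin{main}
Let $f$ be a circle diffeomorphism of finite type with irrational rotation
number. Then $f$ is non-linearizable if and only if its resonances materialize.
\end{main}
Thus a non-linearizable $f$ of finite type has a sequence of periodic orbits in
$\C/\Z$, of periods $q_{n_{j}}$, whose imaginary parts tend uniformly to $0$.
Since $f$ is minimal and uniquely ergodic on the circle, these orbits converge to
the circle in the Hausdorff metric and equidistribute to the invariant measure.

The counterexamples in \cite{PM93} leave two natural problems.
\begin{que}
\label{que:family}
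Is Arnold's conjecture true, with no restriction on the rotation number, for
trigonometric polynomials and rational maps?
\end{que}
\begin{que}
\label{que:arith}
Is it true for all circle diffeomorphisms when the rotation number is not too
well approximated by rationals? In particular, is it true for the Brjuno numbers
that do not satisfy condition ${\mathcal H}$?
\end{que}

\subsection{Discussing the questions}
The Main Theorem answers question \ref{que:family}. Its proof goes through an
affirmative answer to question \ref{que:arith} (theorem \ref{teo:lin}).

The closest earlier results concern the analogous problem for an irrationally
indifferent fixed point. Yoccoz \cite{Yoc95} proved that a non-linearizable fixed
point of a quadratic polynomial is accumulated by cycles. P\'{e}rez-Marco
\cite{PM93} proved the same property for every non-linearizable germ such that the
series in (\ref{equ:pm}) converges. Recently Dudko, Luo and Zhang \cite{DLZ} showed
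that the Brjuno condition is necessary for the linearization of polynomials.
Geyer \cite{Gey26} obtained both the necessity of the Brjuno condition and the
existence of small cycles for all rational maps of degree at least two and all
transcendental meromorphic functions with finitely many singular values.

These theorems do not apply to circle diffeomorphisms. A germ is close to a
rotation near its fixed point, whereas a circle diffeomorphism need not be close
to a rotation in any annulus. This is the reason why there are non-linearizable
diffeomorphisms with Brjuno rotation number. As far as we know the positive
theorem of P\'{e}rez-Marco had no counterpart in this non-perturbative setting.
For the family (\ref{equ:arnold}) with $b \neq 0$, Geyer \cite{Gey01} proved that
$f$ is non-linearizable whenever $\theta$ is not a Brjuno number. By the Main
Theorem the resonances of all these maps materialize.

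\section{Studying diffeomorphisms without cycles}
The Main Theorem is a consequence of two independent results. The first one is
valid for every circle diffeomorphism.
\begin{teo}
\label{teo:lin}
Let $f$ be a circle diffeomorphism with irrational rotation number. Suppose that
there exists $0 < \gamma <1$ such that $\log \log q_{n+1} \leq q_{n}^{\gamma}$ for
all large $n$. If the resonances of $f$ do not materialize then $f$ is linearizable.
\end{teo}
Brjuno numbers satisfy $\log q_{n+1} = o(q_{n})$, so the theorem applies to them.
The range of $\gamma$ is sharp, since a number with
$q_{n}/2 \leq \log \log q_{n+1} \leq q_{n}$ satisfies (\ref{equ:pm}). We do not
determine the exact set of rotation numbers for which the conclusion holds.

The second result says that the iterates of a map of finite type cannot be
extremely close to the identity.
\begin{teo}
\label{teo:gap}
Let $f$ be a circle diffeomorphism of finite type such that $\hat{f}$ is not a
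M\"{o}bius transformation. Then there exists $C>0$ such that
\[ \sup_{z \in \Cir} |\hat{f}^{q}(z) - z| \geq \exp (- \exp (C \sqrt{q})) \]
for all large $q$.
\end{teo}
The two theorems are connected by the next proposition.
\begin{pro}
\label{pro:harnack}
Let $f$ be a circle diffeomorphism whose rotation number is irrational, with
partial quotients $a_{n}$. If the resonances of $f$ do not materialize then
\[ \sup_{x \in \R} |f^{q_{n}}(x) - x - p_{n}| \leq 2 \, a_{n+1}^{-2/3} \]
for all large $n$.
\end{pro}

\subsection{Outline of the proofs}
In the absence of cycles the function $f^{q_{n}}(z)-z-p_{n}$ has no zeros, so the
logarithm of its modulus is harmonic. Proposition \ref{pro:harnack} follows from
Harnack's inequality.

The inverse branches of $\hat{f}^{q}$ have $O(q)$ singular points. Hence most rays
can be covered by $O(\sqrt{q})$ discs that avoid these points. If $\hat{f}^{q}$ is
very close to the identity on the circle then this property propagates along such
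rays. This is impossible since $\hat{f}$ is not injective, and we obtain
theorem \ref{teo:gap}.

Geyer \cite{Gey26} finds small cycles by the same general scheme: Harnack's
inequality, the count of the singular values and the lack of injectivity reduce
the problem to the rotation numbers covered by \cite{PM93}. He uses an energy
estimate that gives much better bounds than our chain of discs. The rough bound
is enough here.

Most of the work is in theorem \ref{teo:lin}. We use the renormalization of
Yoccoz \cite{Yoc95}, \cite{Yoc02}, which is based on a gluing construction of
Douady and Ghys. It replaces a map with rotation number $\alpha$, defined in a strip
of height $\Delta$, with a new map defined in a strip of height $\tilde{\Delta}$.
If there are no fixed points we obtain two estimates, roughly
\[ \tilde{\Delta} \geq \frac{\Delta - \log \log (1/\alpha)}{\alpha}
\qquad {\rm and} \qquad \tilde{\Delta} \geq \frac{1}{\alpha^{1-\delta}} . \]
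The first one is the version for strips of the idea of P\'{e}rez-Marco \cite{PM93}
that the absence of fixed points turns $\log (1/\alpha)$ into
$\log \log (1/\alpha)$. It is useless if $\alpha$ is very small compared to
$e^{-e^{\Delta}}$. The second one deals with exactly that case, and $\delta>0$ is
as small as we wish once $\Delta$ is large. Together they show that the $n$-th
renormalization has height at least $q_{n}^{1-o(1)}$, whatever the rotation number
is. The arithmetic hypothesis then allows us to use only the first estimate from
some step on, and the losses have a finite sum.

\section{Closest returns in the complex domain}
Let $f$ be a circle diffeomorphism with irrational rotation number $\theta$. By
subtracting an integer from $f$ we always suppose $0<\theta<1$. We define
$\theta_{0}=\theta$, $a_{n+1} = \lfloor 1/\theta_{n} \rfloor$ and
$\theta_{n+1} = 1/\theta_{n} - a_{n+1}$. The convergents $p_{n}/q_{n}$
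($n \geq 0$) are given by $(q_{-1},p_{-1})=(0,1)$, $(q_{0},p_{0})=(1,0)$ and
\[ (q_{n+1},p_{n+1}) = a_{n+1} (q_{n},p_{n}) + (q_{n-1},p_{n-1}) . \]
Denote $\beta_{n} = |q_{n} \theta - p_{n}| = \theta_{0} \cdots \theta_{n}$. We have
\begin{equation}
\label{equ:cf}
\frac{1}{2 q_{n+1}} < \beta_{n} < \frac{1}{q_{n+1}}, \qquad
\theta_{n} \theta_{n+1} < \frac{1}{2}, \qquad q_{n+2} \geq 2 q_{n} .
\end{equation}
We write $f_{n} = f^{q_{n}} - p_{n}$ and
$Q(A,H) = \{ w \in \C : |\re w| < A, \ |\im w| < H \}$.

If $h>0$ is small then $f$ is holomorphic in $S_{h}$ and $\re f' >0$, so $f$ is
injective in $S_{h}$. Once such a strip has been chosen, we say that $f_{n}$ is
{\it defined} at $z$ if all the points $z, f(z), \hdots, f^{q_{n}}(z)$ belong to
$S_{h}$. We use the same convention for the expression of $f_{n}$ in an affine
coordinate.

Given $n \geq 1$ and $x \in \R$ we denote
\begin{equation}
\label{equ:resc}
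\begin{array}{c}
m(x) = f_{n-1}(x)-x, \qquad \Lambda(w) = x - m(x) w, \\[3pt]
G = \Lambda^{-1} \circ f_{n-1} \circ \Lambda, \qquad
F = \Lambda^{-1} \circ f_{n} \circ \Lambda .
\end{array}
\end{equation}
The signs of $f_{n}-Id$ alternate and $f_{n+1} = f_{n}^{a_{n+1}} \circ f_{n-1}$.
Therefore
\begin{equation}
\label{equ:order}
-1 = G(0) < 0 < F(0) < \hdots < F^{a_{n+1}}(0) < G^{-1}(0) .
\end{equation}
The next result is a form of the Denjoy--Yoccoz lemma (see \cite{Yoc02},
\cite{PM18}). We include a short proof.
\begin{pro}
\label{pro:denjoy}
Fix a small $h>0$ and numbers $R, \epsilon>0$. If $n$ is large then for any
$x \in \R$ the maps $G$ and $F$ are defined in $Q(R,R)$ and satisfy there
\[ |G(w)-w+1| \leq \epsilon, \qquad |F(w)-w| \leq 1+\epsilon . \]
\end{pro}
\begin{proof}
Denote $M = \max |m|$. The first $q_{n}$ iterates of the interval with endpoints
$x$ and $f_{n-1}(x)$ have disjoint interiors in $\R/\Z$. By bounded distortion
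there exists $C=C(f)$ such that
\begin{equation}
\label{equ:real}
\max_{0 \leq j \leq q_{n}} Df^{j}(x) |m(x)| \leq C M, \qquad
\sum_{0 \leq j<q_{n}} (Df^{j}(x) m(x))^{2} \leq C M .
\end{equation}
We have $M \to 0$ when $n \to \infty$ by Denjoy's theorem. We also use the improved
Denjoy inequality, which says in particular that $Df^{q_{n}} \to 1$ uniformly
in $\R$ (\cite{Her}, \cite{Yoc84}, see also \cite{EFK}).

For $x \in \R$ and $\im z>0$ denote $d(x,z) = |z-x|^{2}/ \im z \geq |z-x|$.
Let $f[u,v] = (f(u)-f(v))/(u-v)$. If $z$ is close to $x$ we have
\[ d(f(x),f(z)) = d(x,z) \frac{f[x,z] \, f[x,\overline{z}]}{f[z,\overline{z}]} . \]
Moreover
\[ \log f[u,v] = \log f'(x) + \frac{f''(x)}{2 f'(x)} (u+v-2x) +
O(|u-x|^{2} + |v-x|^{2}) . \]
The linear terms cancel in the previous quotient. Thus there are $C_{1}>0$ and
$0<d_{*}<h$ such that
\[ d(f(x),f(z)) \leq f'(x) \, d(x,z) \exp (C_{1} d(x,z)^{2})
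\quad {\rm if} \ d(x,z) \leq d_{*} . \]
Consider $z=x+iy$ with $0<y \leq 4 R |m(x)|$. By (\ref{equ:real}) and induction on
$j$ we obtain for large $n$ that
\begin{equation}
\label{equ:horo}
|f^{j}(z)-f^{j}(x)| \leq d(f^{j}(x),f^{j}(z)) \leq 2 y Df^{j}(x) \leq d_{*}
\end{equation}
for $0 \leq j \leq q_{n}$. Indeed the product of the exponential factors is at most
$\exp (64 C_{1} C R^{2} M)$, and this is less than $2$. The case $y<0$ is symmetric.

Since $m' \to 0$ uniformly, we have $|m(x')| \geq |m(x)|/2$ if
$|x'-x| \leq 2R |m(x)|$ and $n$ is large. On the segment $(-2R,2R)$ the functions
$G(w)-w+1$ and $F(w)-w-F(0)$ tend to $0$, uniformly in $x$, and
$0<F(0)<G^{-1}(0) \to 1$. Now (\ref{equ:horo}) implies that $G$ and $F$ are defined
and uniformly bounded in $Q(2R,2R)$. By Montel's theorem the two functions tend
to $0$ in $Q(R,R)$.
\end{proof}
\begin{proof}[Proof of proposition \ref{pro:harnack}]
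Choose a small $h$ such that there are no $p_{n}/q_{n}$-cycles in $S_{h}$ for large
$n$. We apply proposition \ref{pro:denjoy} with $R=10$ and $\epsilon=1/2$. The function
\[ u(w) = \log \frac{2}{|F(w)-w|} \]
is harmonic and positive in $|w|<10$. Since $G^{-1}(0) \leq 2$, equation
(\ref{equ:order}) provides $w \in [0,2]$ such that $F(w)-w \leq 2/a_{n+1}$. Harnack's
inequality gives $u(0) \geq (2/3) u(w) \geq (2/3) \log a_{n+1}$. Hence
$|f_{n}(x)-x| = |m(x)| F(0) \leq 2 a_{n+1}^{-2/3}$ for any $x \in \R$.
\end{proof}

\section{Renormalization in the absence of cycles}
\begin{defi}
A renormalization of order $n \geq 1$ of $f$ is a map
$g = \Phi \circ f_{n} \circ \Phi^{-1}$, where $\Phi$ is a real analytic
diffeomorphism of $\R$, not necessarily increasing, such that
$\Phi \circ f_{n-1} = \Phi -1$.
\end{defi}
The map $g$ is a circle diffeomorphism with rotation number
$\beta_{n}/\beta_{n-1} = \theta_{n}$.
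\begin{rem}
\label{rem:back}
If $g$ is linearizable then so is $f$. Indeed in this case an analytic
diffeomorphism of $\R$ conjugates both $f_{n-1}$ and $f_{n}$ to translations. These
two maps generate the same group as $f$ and $x \mapsto x+1$. So a constant multiple
of that diffeomorphism commutes with $x \mapsto x+1$ and linearizes $f$.
\end{rem}
\begin{defi}
Let $\alpha \in (0,1)$ be irrational and $\Delta>0$. We denote by
$\cR(\alpha,\Delta)$ the set of circle diffeomorphisms $g$ with rotation number
$\alpha$ such that
\begin{itemize}
\item $g$ is holomorphic in $S_{\Delta}$ and satisfies there $|g(z)-z| \leq 2$ and
$|g'(z)-1| \leq 1/2$,
\item $g$ has no $p/q$-cycle in $S_{\Delta}$ for any convergent $p/q$ of $\alpha$.
\end{itemize}
\end{defi}
An element of $\cR(\alpha,\Delta)$ is injective in $S_{\Delta}$. It has no fixed
points in $S_{\Delta}$ since $0/1$ is a convergent. Clearly
$\cR(\alpha,\Delta) \subset \cR(\alpha,\Delta')$ if $\Delta' \leq \Delta$. We denote
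\[ \tilde{\alpha} = \frac{1}{\alpha} - \left\lfloor \frac{1}{\alpha} \right\rfloor ,
\qquad \omega(\alpha) = \log \log \frac{8}{\alpha} > 0 . \]
We define the {\it exit time} $\tau(g,\Delta,y)$ as the least $j \geq 0$ such that
$g^{j}(z) \not \in S_{\Delta}$ for some $z$ with $|\im z| \leq y$. It is $\infty$ if
there is no such $j$.

The next three propositions are proved in sections \ref{sec:glue} and \ref{sec:step}.
\begin{pro}
\label{pro:enter}
Suppose that the resonances of $f$ do not materialize and fix $\Delta>0$. Then for
all large $n$ the map $f$ has a renormalization of order $n$ in
$\cR(\theta_{n},\Delta)$.
\end{pro}
\begin{pro}
\label{pro:long}
Fix $0<\delta<1$. There are $\Delta_{\delta}, \alpha_{\delta}>0$ such that every
$g \in \cR(\alpha,\Delta_{\delta})$ with $\alpha \leq \alpha_{\delta}$ has a
renormalization of order $1$ in $\cR(\tilde{\alpha}, \alpha^{\delta-1})$.
\end{pro}
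\begin{pro}
\label{pro:sharp}
There is a universal constant $\Delta_{*}>1$ with the following property. Let
$g \in \cR(\alpha,\Delta)$ with $\Delta \geq \Delta_{*}$ and
$\omega(\alpha) \leq \Delta/4$. Denote
\[ \tilde{\Delta} = \frac{\Delta - \omega(\alpha) - 4 \log \Delta}{\alpha} . \]
Then $g$ has a renormalization $\tilde{g} \in \cR(\tilde{\alpha},\tilde{\Delta})$ of
order $1$ such that
\[ \tau \left( \tilde{g}, \tilde{\Delta}, \frac{y+4}{\alpha} \right) \leq
(1+\Delta^{-2}) \, \tau(g,\Delta,y) + 4 \]
for any $0<y \leq \Delta/4$.
\end{pro}
We combine them in a statement that requires no arithmetic condition.
\begin{pro}
\label{pro:growth}
Suppose that the resonances of $f$ do not materialize and fix $0<\kappa<1$. There
exists $c>0$ such that for all large $n$ there is
$g_{n} \in \cR(\theta_{n}, c q_{n}^{\kappa})$ obtained from $f$ by successive
renormalizations.
\end{pro}
\begin{proof}
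Choose $\kappa<\kappa'<1$. Let $\delta = (1-\kappa')/2$ and let $0<\eta<1/4$ satisfy
$(1-2\eta)^{2} \geq 2^{\kappa-\kappa'}$. We claim that there exists $\Delta^{0}$ such
that every $g \in \cR(\alpha,\Delta)$ with $\Delta \geq \Delta^{0}$ has a
renormalization of order $1$ in
\[ \cR(\tilde{\alpha}, (1-2\eta) \Delta \alpha^{-\kappa'}) . \]
If $\omega(\alpha) \leq \eta \Delta$ this follows from proposition \ref{pro:sharp}.
Otherwise $\alpha < 8 \exp(-e^{\eta \Delta})$. For $\Delta^{0}$ large this implies
$\alpha \leq \alpha_{\delta}$ and $\Delta \leq \alpha^{-\delta}$. Then
proposition \ref{pro:long} provides the height
$\alpha^{\delta-1} = \alpha^{-\delta} \alpha^{-\kappa'} \geq \Delta \alpha^{-\kappa'}$.

Take $g_{N} \in \cR(\theta_{N}, 2\Delta^{0})$ given by proposition \ref{pro:enter}.
For $n \geq N$ denote $P_{n} = \theta_{N} \cdots \theta_{n-1}$. We have
$P_{n} \leq 2^{-\lfloor (n-N)/2 \rfloor}$ by (\ref{equ:cf}), so
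\[ \Delta_{n} \stackrel{def}{=} 2 \Delta^{0} (1-2\eta)^{n-N} P_{n}^{-\kappa'}
\geq \Delta^{0} P_{n}^{-\kappa} \geq \Delta^{0} . \]
Hence we can apply the claim indefinitely and we get
$g_{n} \in \cR(\theta_{n},\Delta_{n})$ for any $n \geq N$. Finally
$P_{n}^{-1} = \beta_{N-1}/\beta_{n-1} \geq \beta_{N-1} q_{n}$.
\end{proof}

\section{Proof of the main theorem}
Here we assume theorem \ref{teo:gap} and propositions \ref{pro:enter},
\ref{pro:long} and \ref{pro:sharp}. Their proofs occupy the last three sections.
\begin{proof}[Proof of theorem \ref{teo:lin}]
Fix $\gamma<\kappa<1$. For large $N$ let $g_{N} \in \cR(\theta_{N},D_{N})$, with
$D_{N} = c q_{N}^{\kappa}$, be given by proposition \ref{pro:growth}. The number
$E = \beta_{N-1} D_{N}$ is comparable to $q_{N}^{\kappa-1}$. Since
$1/\theta_{n} \leq 2 q_{n+1}$ we have $\omega(\theta_{n}) = O(q_{n}^{\gamma})$. Thus
(\ref{equ:cf}) implies
\[ T \stackrel{def}{=} \sum_{n \geq N} \beta_{n-1}
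\left( \omega(\theta_{n}) + 4 \log (2 q_{n}) + 5 \right) = O(q_{N}^{\gamma-1}) . \]
We fix $N$ so large that $8T \leq E \leq 1$ and $D_{N} \geq 2 \Delta_{*}$. Let
$y_{N}=1$ and
\[ D_{n+1} = \frac{D_{n} - \omega(\theta_{n}) - 4 \log D_{n}}{\theta_{n}}, \qquad
y_{n+1} = \frac{y_{n}+4}{\theta_{n}} \]
for $n \geq N$. Equivalently
\[ \beta_{n} D_{n+1} = \beta_{n-1} (D_{n} - \omega(\theta_{n}) - 4 \log D_{n}), \qquad
\beta_{n} y_{n+1} = \beta_{n-1} (y_{n}+4) . \]
We obtain by induction that
\[ \frac{7E}{8} \leq E-T \leq \beta_{n-1} D_{n} \leq E, \qquad
\beta_{n-1} y_{n} \leq T \leq \frac{E}{8} . \]
Notice that the upper bound gives $D_{n} \leq 2 q_{n}$, as is needed to compare the
losses with $T$. We deduce that $D_{n} \geq \Delta_{*}$,
$\omega(\theta_{n}) \leq D_{n}/4$ and $y_{n} \leq D_{n}/4$ for any $n \geq N$.
Moreover $D_{n} \geq 7 E q_{n}/8$ grows at least exponentially.

By proposition \ref{pro:sharp} there are successive renormalizations
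$g_{n} \in \cR(\theta_{n},D_{n})$ of $g_{N}$ whose exit times
$\tau_{n} = \tau(g_{n},D_{n},y_{n})$ satisfy
\[ \tau_{n+1} \leq (1+D_{n}^{-2}) \tau_{n} + 4 . \]
If $\tau_{N}$ is finite then $\tau_{n} = O(n)$. But $g_{n}$ moves points by at most
$2$, so $\tau_{n} \geq (D_{n}-y_{n})/2 \geq D_{n}/4$. Therefore $\tau_{N} = \infty$.

Denote $g=g_{N}$ and $\alpha=\theta_{N}$. The orbits of the points of $S_{1}$ never
leave $S_{D_{N}}$. Hence the functions $g^{j} - Id - j \alpha$ are holomorphic in
$S_{1}$ and have uniformly bounded imaginary parts. They are bounded by $1$ in $\R$,
so they are locally uniformly bounded in $S_{1}$. Let $k$ be the limit of a
subsequence of the averages $J^{-1} \sum_{0 \leq j<J} (g^{j} - j \alpha)$. It is real
analytic and non-decreasing, it commutes with $x \mapsto x+1$ and
$k \circ g = k+\alpha$. The zeros of $k'$ form a finite $g$-invariant subset of
$\R/\Z$, which must be empty. Thus $g$ is linearizable, and so is $f$ by
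remark \ref{rem:back}.
\end{proof}
\begin{proof}[Proof of the Main Theorem]
If $k$ linearizes $f$ then $k \circ f = k + \theta$ in some strip $S_{h}$. A
$p/q$-cycle in $S_{h}$ would give $q \theta = p$. So the resonances of $f$ do not
materialize.

Conversely, suppose that they do not materialize. If $\hat{f}$ is a M\"{o}bius
transformation then it is an elliptic automorphism of the unit disc and $f$ is
linearizable. Otherwise theorem \ref{teo:gap} and proposition \ref{pro:harnack} give
\[ \exp (- \exp (C \sqrt{q_{n}})) \leq 4 \pi \, a_{n+1}^{-2/3} \]
for all large $n$. Since $q_{n+1} \leq 2 a_{n+1} q_{n}$ we get
$\log \log q_{n+1} = O(\sqrt{q_{n}})$. We conclude by applying
theorem \ref{teo:lin} with $\gamma = 2/3$.
\end{proof}
\begin{rem}
\label{rem:examples}
Let $f(x) = x + P(e^{2 \pi i x})$ be a circle diffeomorphism, where $P$ is a
rational function. Then $\hat{f}(z) = z \exp (2 \pi i P(z))$ and the form
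$d \hat{f}/\hat{f}$ is rational. Let $\Omega$ be the complement of its poles. The
metric $|d \hat{f}/\hat{f}|$ is complete in $\Omega$. Outside of the finitely many
zeros of the form, $\hat{f}$ is a local isometry to $\C^{*}$ with the metric $|dz/z|$.
So every rectifiable path in $\C^{*}$ that avoids the critical values can be lifted.
Hence $f$ is of finite type.
\end{rem}

\section{Iterates of maps of finite type}
In this section we prove theorem \ref{teo:gap}. We denote by $B(z,r)$ the open disc
with center $z$ and radius $r$.
\begin{lem}
\label{lem:disc}
There are $c, \epsilon_{*} \in (0,1)$ with the following property. Let $\psi$ be an
injective meromorphic function in $B(z,r)$ and let $0<\epsilon \leq \epsilon_{*}$.
Suppose that $|\psi - Id| \leq \epsilon r$ on a continuum
$E \subset \overline{B(z,r/2)}$ of diameter at least $r/8$. Then
$|\psi - Id| \leq \epsilon^{c} r$ in $B(z,r/2)$.
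\end{lem}
\begin{proof}
We can suppose $z=0$ and $r=1$. Consider a sequence $\psi_{i}$, $E_{i}$,
$\epsilon_{i}$ as in the statement with $\epsilon_{i} \to 0$. Each $E_{i}$ contains
four points at mutual distances at least $1/24$. A disc of diameter $1/100$ misses
three of them, so in such a disc $\psi_{i}$ omits three bounded and uniformly
separated values. Thus $(\psi_{i})$ is a normal family in $B(0,1)$. Any limit function
is the identity on a non-trivial continuum, hence everywhere.

As a consequence $|\psi - Id| \leq 1$ in $B(0,3/4)$ if $\epsilon_{*}$ is small. By
Beurling's estimate (see \cite{GM}) the harmonic measure of $E$ in
$B(0,3/4) \setminus E$ is bounded from below in $B(0,1/2) \setminus E$ by a universal
constant $c>0$. We conclude by the two constants theorem.
\end{proof}
\begin{proof}[Proof of theorem \ref{teo:gap}]
We can suppose $\Sigma \neq \emptyset$. Let $\Sigma_{q}$ be the set of the points
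$\hat{f}^{j}(s)$, with $s \in \Sigma$ and $0 \leq j<q$, that are defined. It has at
most $N = q \, \sharp \Sigma$ elements. Let $U$ be a simply connected domain disjoint
from $\Sigma_{q}$. The inverse branches of $\hat{f}$ map $U$ onto simply connected
domains disjoint from $\Sigma_{q-1}$. By induction every local inverse of
$\hat{f}^{q}$ at a point of $U$ extends to an injective meromorphic function $\psi$ in
$U$ such that $\hat{f}^{q} \circ \psi = Id$.

An injective holomorphic map $\Sph \setminus \Sigma \to \Sph$ is a M\"{o}bius
transformation. So the covering $\hat{f}$ has degree at least $2$. Hence there are a
closed disc $V$ and a conformal map $\iota$, defined near $V$, such that
$\hat{f} \circ \iota = \hat{f}$ and $V \cap \iota(V) = \emptyset$. We can suppose that
$V$ and $\iota(V)$ are contained in an annulus ${\mathcal A} = \{ 1/R<|z|<R \}$ with
$R \geq 2$.

Denote $r(z) = \min (1, {\rm dist}(z,\Sigma_{q} \cap \C))$. It is a $1$-Lipschitz
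function. For $s \leq 1$ the set $\{ z \in {\mathcal A} : r(z)<s \}$ has area at most
$\pi N s^{2}$. Therefore
\[ \int_{\mathcal A} \frac{dx \, dy}{r} =
\int_{0}^{\infty} {\rm area} \{ z \in {\mathcal A} : r(z)<1/v \} \, dv
\leq \pi (R^{2}+1) \sqrt{N} . \]
We say that a radial segment $\Gamma$ joining the two boundary components of
${\mathcal A}$ is {\it good} if $\int_{\Gamma} |dz|/r(z) \leq L \sqrt{q}$. By Chebyshev's
inequality the union of the other radial segments has area $O(1/L)$, uniformly in $q$.
We fix $L$ so large that for every $q$ there exists $z_{*} \in V$ such that both
$z_{*}$ and $\iota(z_{*})$ lie on good segments.

Let $C = 1 + 5 L \log (2/c)$ and suppose that
\begin{equation}
\label{equ:close}
\sup_{\Cir} |\hat{f}^{q} - Id| < \exp (- \exp (C \sqrt{q}))
\end{equation}
for infinitely many $q$. We claim that along these values $\hat{f}^{q}$ is defined on
the good segments and $\hat{f}^{q}(z) - z \to 0$ uniformly on them. This is a
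contradiction, since $\hat{f}^{q}(z_{*}) = \hat{f}^{q}(\iota(z_{*}))$ and the distance
between $V$ and $\iota(V)$ is positive.

Let $z$ be a point of a good segment $\Gamma$ and let $z_{0}$ be the point of
$\Gamma \cap \Cir$. We have
\[ L \sqrt{q} \geq \int_{0}^{1} \frac{ds}{r(z_{0})+s} \geq \log \frac{1}{r(z_{0})} . \]
Given $z_{k}$ denote $r_{k} = r(z_{k})$. If $|z-z_{k}| > r_{k}/4$ we define $z_{k+1}$ by
moving a distance $r_{k}/4$ towards $z$; otherwise we stop. Along this step we have
$3r_{k}/4 \leq r \leq 5r_{k}/4$, so the step contributes at least $1/5$ to
$\int_{\Gamma} |dz|/r$. Thus there are at most $5 L \sqrt{q}$ steps. Moreover
\[ E_{k+1} \stackrel{def}{=} \overline{B(z_{k+1},r_{k+1}/8)} \subset B(z_{k},r_{k}/2) . \]
Let $\psi_{0}$ be the inverse branch of $\hat{f}^{q}$ in $B(z_{0},r_{0})$ that extends the
inverse of $\hat{f}^{q}: \Cir \to \Cir$. Let $\psi_{k+1}$ be the inverse branch in
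$B(z_{k+1},r_{k+1})$ that coincides with $\psi_{k}$ in $E_{k+1}$. Denote
$E_{0} = \Cir \cap \overline{B(z_{0},r_{0}/2)}$ and
\[ \epsilon_{k} = \exp \left( - \frac{1}{2} \left( \frac{c}{2} \right)^{k}
e^{C \sqrt{q}} \right) . \]
By the choice of $C$ we have $\epsilon_{k} \leq \exp (-e^{\sqrt{q}}/2)$ for
$k \leq 5L \sqrt{q}$. So for large $q$ all these numbers satisfy
$\epsilon_{k} \leq \epsilon_{*}$ and $(4/3) \epsilon_{k}^{c} \leq \epsilon_{k+1}$.

Equation (\ref{equ:close}) and the lower bound for $r_{0}$ imply
$|\psi_{0} - Id| \leq \epsilon_{0} r_{0}$ on $E_{0}$ if $q$ is large. If
$|\psi_{k} - Id| \leq \epsilon_{k} r_{k}$ on $E_{k}$ then lemma \ref{lem:disc} gives
$|\psi_{k} - Id| \leq \epsilon_{k}^{c} r_{k}$ in $B(z_{k},r_{k}/2)$, and hence
$|\psi_{k+1} - Id| \leq \epsilon_{k+1} r_{k+1}$ on $E_{k+1}$. For the last index $k$ we have
$|z-z_{k}| \leq r_{k}/4$. By Rouch\'{e}'s theorem there exists $z'$ such that
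$\psi_{k}(z')=z$ and $|z'-z| \leq \epsilon_{k}^{c}$. Then $\hat{f}^{q}(z) = z'$ and the claim
follows.
\end{proof}

\section{The gluing construction}
\label{sec:glue}
All our renormalizations are provided by the next proposition. The construction is
standard \cite{Yoc95}, \cite{Yoc02}, but we need to keep track of the heights and of
the cycles.
\begin{pro}
\label{pro:glue}
Let $f$ be a circle diffeomorphism with irrational rotation number, holomorphic and
injective in $S_{h}$. Let $n \geq 1$ and suppose that $f$ has no $p_{k}/q_{k}$-cycle in
$S_{h}$ for any $k \geq n$. Let $\Lambda$ be an invertible real affine map and denote
$G = \Lambda^{-1} \circ f_{n-1} \circ \Lambda$, $F = \Lambda^{-1} \circ f_{n} \circ \Lambda$.
Consider numbers
\[ 0<\epsilon \leq \frac{1}{100}, \quad H \geq 100, \quad 20 \leq A \leq 20H, \quad
H \leq H' \leq 10H \]
such that
\begin{itemize}
\item[(a)] $G$ is defined in $Q(A,H'+3 \epsilon A+2)$ and satisfies there
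$|G(w)-w+1| \leq \epsilon$,
\item[(b)] $F$ is defined in $Q(3,H+1)$ and maps it into $Q(A/2,H')$.
\end{itemize}
Then $f$ has a renormalization $g \in \cR(\theta_{n},\Delta)$ of order $n$, where
\[ \Delta = (1-5\epsilon) H - 2 \log H . \]
Moreover for any $w \in Q(2,H)$ there exists a point $Z$ such that
$|\im Z| \leq (1+5\epsilon)(|\im w|+2)$ and the following holds. If
$Z, \hdots, g^{N-1}(Z)$ belong to $S_{\Delta}$ then there are $l \in \Z$ and $w'$, with
$|\re w'|<2$, such that $\Lambda(w)$ and $\Lambda(w') + N p_{n} + l p_{n-1}$ are joined by
an orbit of $f$ in $S_{h}$.
\end{pro}
\begin{proof}
{\it The coordinate.} By Cauchy's estimate $|G'-1| \leq \epsilon$ in the convex set
$Q(A-1,H'+3\epsilon A+1)$, so $G$ is injective there. By Rouch\'{e}'s theorem its inverse
is defined in $Q(A-3,H'+3\epsilon A)$ and $|G^{-1}(w)-w-1| \leq \epsilon$. Let
$X = Q(3A/4,H'+\epsilon A)$. We define $\sigma: X \to \C$ by
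\[ \sigma(-s+iy) = iy + s (G(iy)-iy) \ \ (0 \leq s \leq 1), \qquad
\sigma(\zeta-1) = G(\sigma(\zeta)) . \]
Induction on the number of applications of $G^{\pm 1}$ gives
\begin{equation}
\label{equ:sigma}
|\sigma(\zeta)-\zeta| \leq \epsilon (|\re \zeta|+2) \leq \epsilon A .
\end{equation}
So the values stay in $Q(A-3,H'+3\epsilon A)$ and the definition makes sense. By
(\ref{equ:sigma}) and Brouwer's theorem $\sigma(X)$ contains $Q(A/2,H')$.

We have $||D\sigma - Id|| \leq 2\epsilon$ for $-1 < \re \zeta < 0$ and
$||D\sigma - Id|| \leq 4\epsilon$ for $-2 < \re \zeta < -1$. Thus $\sigma$ is injective in
$X \cap \{ -2 \leq \re \zeta \leq 0 \}$. Suppose $\sigma(\zeta) = \sigma(\zeta')$ with
$\re \zeta' \leq \re \zeta$. By applying a power of $G$ we can assume
$-1<\re \zeta \leq 0$. Then (\ref{equ:sigma}) implies
$|\zeta-\zeta'| \leq \epsilon (6+|\zeta-\zeta'|)$. So $|\zeta-\zeta'|<1$ and hence
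$\zeta=\zeta'$. Therefore $\sigma$ is a $K$-quasiconformal embedding with
$K = 1+5\epsilon$.

The Beltrami coefficient of $\sigma$ is $1$-periodic and symmetric with respect to $\R$.
We extend it periodically to $S_{H'+\epsilon A}$ and by $0$ to the rest of $\C$. Let $\chi$
be the quasiconformal homeomorphism of $\C$ with this coefficient that fixes $0$ and $1$.
It commutes with $z \mapsto z+1$ and with the complex conjugation. So it induces, by
means of $e^{2 \pi i z}$, a $K$-quasiconformal homeomorphism of the unit disc fixing $0$.
Such a map is bounded by $4|z|^{1/K}$ by the Hersch--Pfluger inequality (see \cite{LV}).
Applying this to $\chi$ and $\chi^{-1}$ we get
\begin{equation}
\label{equ:chi}
\frac{|\im \zeta|}{K} - 1 \leq |\im \chi(\zeta)| \leq K (|\im \zeta|+1) .
\end{equation}
The map $\Phi = \chi \circ \sigma^{-1}$ is conformal in $\sigma(X)$ and satisfies
$\Phi \circ G = \Phi - 1$. This equation extends its restriction to the real axis to an
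analytic diffeomorphism of $\R$. Then $g = \Phi \circ F \circ \Phi^{-1}$ is a
renormalization of order $n$ of $f$.

{\it The height.} We have $\sigma(Q(2,H)) \subset Q(3,H+1)$. By (b) the map $g$ is
holomorphic in $\chi(Q(2,H))$. The identity $g(Z+1)=g(Z)+1$ holds by analytic
continuation if both $Z$ and $Z+1$ are in this set. So $g$ extends to $\chi(S_{H})$. By
(\ref{equ:chi}) this set contains $S_{D}$, where $D = H/K-1$, and
$|\im g| \leq K(H'+\epsilon A+1) \leq 11H$.

The function $u = g - Id = \sum u_{k} e^{2 \pi i k z}$ is real on $\R$ and
$|\im u| \leq 12H$ in $S_{D}$. Hence $|u_{k}| \sinh (2 \pi |k| D) \leq 12H$ and
$|u_{k}| \leq 30 H e^{-2 \pi |k| D}$ for $k \neq 0$. Since $\Delta \leq D - \log H$ we obtain
\[ \max (|u-u_{0}|,|u'|) \leq 60 H \sum_{k \geq 1} 2 \pi k H^{-2 \pi k} \leq \frac{1}{2} \]
in $S_{\Delta}$. The function $u$ takes the value $\theta_{n} \in (0,1)$ at some real point.
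Thus $|u| \leq 2$ in $S_{\Delta}$.

{\it The orbits.} Let $(q,p) \in \Z^{2}$. We say that $z$ is linked to $z'$ with label
$(q,p)$ if $f^{q}(z) = z'+p$ through an orbit contained in $S_{h}$; it is a backward orbit
if $q<0$. Since $f$ is injective in $S_{h}$, links can be composed and their labels
are added.

Given $Z \in \chi(S_{H'+\epsilon A})$ we write $\chi^{-1}(Z) = \zeta(Z) + j(Z)$ with
$j(Z) \in \Z$ and $-1<\re \zeta(Z) \leq 0$. Denote $z(Z) = \Lambda(\sigma(\zeta(Z)))$. If
$Z \in S_{\Delta}$ then the definition of $g$ gives
\[ F(\sigma(\zeta(Z))) = \sigma \big( \zeta(g(Z)) + j(g(Z)) - j(Z) \big) . \]
We apply $G^{j(g(Z))-j(Z)}$ to this point and repeat the process. It follows that if
$Z, \hdots, g^{N-1}(Z)$ belong to $S_{\Delta}$ then $z(Z)$ is linked to $z(g^{N}(Z))$ with
label
\begin{equation}
\label{equ:label}
N (q_{n},p_{n}) + \big( j(g^{N}(Z)) - j(Z) \big) (q_{n-1},p_{n-1}) .
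\end{equation}
Suppose $g^{N}(Z) = Z+l$ where $l/N$ is the convergent of index $i \geq 0$ of
$\theta_{n}$. Then $z(g^{N}(Z)) = z(Z)$ and the label is $(q_{n+i},p_{n+i})$. This is
excluded by hypothesis, so $g \in \cR(\theta_{n},\Delta)$.

Finally, given $w \in Q(2,H)$ we take $Z = \Phi(w)$. We have $|\sigma^{-1}(w)-w|<1$ by
(\ref{equ:sigma}), so (\ref{equ:chi}) gives the bound for $|\im Z|$. The point $\Lambda(w)$ is
linked to $z(Z)$ with a label that is a multiple of $(q_{n-1},p_{n-1})$. By
(\ref{equ:label}) the point $w' = \sigma(\zeta(g^{N}(Z)))$ has the required property.
\end{proof}
\begin{proof}[Proof of proposition \ref{pro:enter}]
Choose a small $h$ such that there are no $p_{k}/q_{k}$-cycles in $S_{h}$ for large $k$.
Let $\epsilon = 1/100$ and let $H \geq 100$ satisfy $(1-5\epsilon)H - 2\log H \geq \Delta$.
We take $A=20H$, $H'=10H$ and $\Lambda$ as in (\ref{equ:resc}) with $x=0$. For large $n$
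conditions (a) and (b) follow from proposition \ref{pro:denjoy} with $R=20H$.
\end{proof}

\section{The two renormalization steps}
\label{sec:step}
It remains to prove propositions \ref{pro:long} and \ref{pro:sharp}. Let
$g \in \cR(\alpha,\Delta)$ with $\Delta \geq 3$. We denote $t = g - Id$ and
$a = \lfloor 1/\alpha \rfloor$. We apply proposition \ref{pro:glue} to $g$ with $n=1$, so
$G$ and $F$ are the expressions of $g$ and $g^{a}-1$ in an affine coordinate. Both proofs
rely on the following estimate.
\begin{lem}
\label{lem:log}
Let $\log (t/\alpha)$ be the branch that is real on $\R$. If $|\im z| \leq \Delta-1$ then
\[ \left| \log \frac{t(z)}{\alpha} \right| \leq
20 \log \left( \frac{2}{\alpha} \right) e^{-2 \pi (\Delta - |\im z|)} . \]
\end{lem}
\begin{proof}
The function $t$ has no zeros in $S_{\Delta}$ and is positive on $\R$. So
$\ell = \log (t/2) = \sum \ell_{k} e^{2 \pi i k z}$ is holomorphic and periodic in
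$S_{\Delta}$, real on $\R$, and $\re \ell \leq 0$. Denote $L = -\ell_{0}$. The non-negative
function $x \mapsto - \re \ell (x+iy)$ has mean value $L$ and Fourier coefficients
$-\ell_{k} \cosh (2 \pi k y)$. Letting $y \to \Delta$ we get
$|\ell_{k}| \leq 2 L e^{-2 \pi |k| \Delta}$. Hence
\[ |\ell(z)+L| \leq 5 L e^{-2 \pi (\Delta - |\im z|)} \]
for $|\im z| \leq \Delta-1$. There is a real point $x$ such that $t(x)=\alpha$. The previous
inequality at $x$ implies $L \leq 2 \log (2/\alpha)$. We conclude by estimating
$|\ell(z)-\ell(x)|$.
\end{proof}
\begin{proof}[Proof of proposition \ref{pro:long}]
Choose $\Delta_{\delta} \geq 3$ such that $20 e^{-2\pi(\Delta_{\delta}-2)} \leq \delta/2$. By
lemma \ref{lem:log} we have
\[ |t| \leq s \stackrel{def}{=} 2 \alpha^{1-\delta/2} \]
in $S_{2}$. Thus $|t'| \leq s$ and $|t''| \leq 2s$ in $S_{1}$. Denote $x_{j} = g^{j}(0)$ and
$t_{j} = t(x_{j})$. We take
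\[ \Lambda(w) = - t_{0} w, \quad \epsilon = \frac{1}{100}, \quad H = \frac{10^{-4}}{s},
\quad A = 20H, \quad H' = 10H \]
and $h=\Delta_{\delta}$. We have $H \geq 100$ if $\alpha_{\delta}$ is small. In the box of
condition (a) we have $|w|<30H$, so $|\Lambda(w)|<1$ and
\[ |G(w)-w+1| = \frac{|t(\Lambda(w)) - t(0)|}{t_{0}} \leq s |w| \leq \epsilon . \]

Let us check condition (b). Consider $w \in Q(3,H+1)$. Denote $z_{j} = g^{j}(\Lambda(w))$ and
$\rho_{j} = (z_{j}-x_{j})/t_{j}$. We have $|\rho_{0}|<2H$. Suppose $|\rho_{j}| \leq 3H$. Then
$z_{j} \in S_{1}$ and
\[ \rho_{j+1} = \rho_{j} \, \frac{g[x_{j},z_{j}]}{g[x_{j},x_{j+1}]} , \]
where the brackets are divided differences. The denominator is at least $1/2$. It differs
from the numerator by at most $s |z_{j}-x_{j+1}| \leq 4 H s t_{j}$. Hence
$|\rho_{j+1}| \leq |\rho_{j}| e^{t_{j}/1000}$. Since
\[ t_{0} + \hdots + t_{a-1} = x_{a} < 1 < x_{a+1} , \]
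we obtain by induction that $|\rho_{j}| \leq 3H$ for $0 \leq j \leq a$. Moreover
$|t_{a}-t_{0}| = |t(x_{a})-t(1)| \leq s t_{a}$, so $t_{a} \leq 2 t_{0}$. Therefore
\[ |F(w)| = \frac{|z_{a}-1|}{t_{0}} \leq (3H+1) \frac{t_{a}}{t_{0}} < 10H . \]
Proposition \ref{pro:glue} provides a renormalization of height at least $H/2$. This is
greater than $\alpha^{\delta-1}$ if $\alpha_{\delta}$ is small.
\end{proof}
\begin{proof}[Proof of proposition \ref{pro:sharp}]
All the inequalities below hold if $\Delta_{*}$ is large enough. Denote
$Y = \Delta - \omega(\alpha) - \log \Delta$ and $\epsilon = \Delta^{-2}$. Since
$\log (2/\alpha) \leq e^{\omega(\alpha)}$, lemma \ref{lem:log} gives
$|\log (t/\alpha)| \leq 20 \Delta^{-6}$ in $S_{Y}$. Hence
\begin{equation}
\label{equ:trans}
|g(z) - z - \alpha| \leq \epsilon \alpha \quad {\rm for} \ z \in S_{Y} .
\end{equation}
We take $h=Y$ and
\[ \Lambda(w) = - \alpha w, \quad A = \frac{20}{\alpha}, \quad H = \frac{Y-9}{\alpha},
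\quad H' = \frac{Y-6}{\alpha} . \]
The map $\Lambda$ sends the box of condition (a) into $S_{Y-3}$, so (a) follows from
(\ref{equ:trans}). Let $z \in \Lambda(Q(3,H+1)) \subset Q(3,Y-8)$. By (\ref{equ:trans}) we have
$|g^{j}(z)-z-j\alpha| \leq \epsilon$ for $0 \leq j \leq a$, and these points are in $S_{Y}$. Thus
$|g^{a}(z)-1-z|<2$ and $g^{a}(z)-1$ belongs to $Q(10,Y-6) = \Lambda(Q(A/2,H'))$. This is
condition (b). Since $\alpha \log (1/\alpha) \leq 1/e$ we have
\[ \alpha \big( (1-5\epsilon)H - 2 \log H \big) \geq Y - 11 - 2 \log \Delta \geq
\alpha \tilde{\Delta} . \]
So proposition \ref{pro:glue} provides $\tilde{g} \in \cR(\tilde{\alpha},\tilde{\Delta})$.

We now compare the exit times. By (\ref{equ:trans}) each step of an orbit in $S_{Y}$ increases
the real part by an amount between $(1-\epsilon)\alpha$ and $(1+\epsilon)\alpha$. It changes the
imaginary part by at most $\epsilon \alpha$. Consider $z$ with $|\im z| \leq y$. We can suppose
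$-1 \leq \re z<0$. Let $z'$ be the first iterate of $z$ with non-negative real part. Then
$\re z' < 2\alpha$ and $|\im z'| \leq y+1$, so $w = \Lambda^{-1}(z')$ belongs to $Q(2,H)$. The
point $Z$ associated to $w$ by proposition \ref{pro:glue} satisfies
\[ |\im Z| \leq (1+5\epsilon) \frac{y+3}{\alpha} \leq \frac{y+4}{\alpha} . \]
Let $N$ be an integer such that $4 < N \leq \tau(\tilde{g},\tilde{\Delta},(y+4)/\alpha)$. The
points $Z, \hdots, \tilde{g}^{N-1}(Z)$ belong to $S_{\tilde{\Delta}}$. The numerators of the
first two convergents of $\alpha$ are $0$ and $1$. Hence $z'$ is joined by an orbit of $g$ in
$S_{Y}$ to a point $\Lambda(w')+N$ with $|\re w'|<2$. The real part of this point exceeds
$\re z' + N-4$. So it is a forward iterate of $z'$, of order greater than
$(N-4)/(1+\epsilon)$. Since $z$ is arbitrary we obtain
$N \leq (1+\epsilon) \tau(g,\Delta,y) + 4$.
\end{proof}

\end{document}
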